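\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[]{Point Sets with optimal discrepancy\\ for curved domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Geometric discrepancy, convex sets, lattice points, chaining.}
\subjclass[2020]{11K38, 11P21, 52A10.}

\begin{abstract}
Schmidt showed that every set of $N$ points in the unit square has discrepancy $\gtrsim N^{1/3}$ with respect to convex sets, and his argument only needs smooth ones. Beck proved the upper bound $N^{1/3}(\log N)^4$. We show that no logarithm is needed once the curvature of the boundary lies in $L^p$ for some $p>1$. There are $N$ points whose discrepancy is $\lesssim N^{1/3}$ for all such domains simultaneously, convex or not, and a bounded number of corners is allowed. This is sharp, and the same bound holds on every compact surface. The construction glues together small pieces of lattices that are rotated according to a hierarchical random rule. The endpoint case of arbitrary convex sets remains open.
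\end{abstract}

\maketitle

\section{Introduction}

\subsection{Introduction.}
Let $P$ be a set of $N$ points in $[0,1]^2$. Its discrepancy with respect to $\Omega\subset\mathbb R^2$ is
$$ D(P,\Omega)=\#(P\cap\Omega)-N\,|\Omega\cap[0,1]^2|.$$
A classical problem is to make this small for all $\Omega$ in an infinite-dimensional family of shapes; see the books of Beck \& Chen \cite{bc} and Matou\v{s}ek \cite{mat}. Schmidt \cite{sch} proved in 1975 that there is always a convex set with
$$|D(P,\Omega)|\gtrsim N^{1/3}.$$
The bound persists if one only admits small $C^2$ perturbations of a disk. In dimension $d\geq3$, random points match Schmidt's corresponding bound $N^{(d-1)/(d+1)}$ up to logarithms (Stute \cite{stute}), and for $d\geq 4$ up to constants (see Kur, Dagan \& Rakhlin \cite{kdr}). In the plane, random points only give $N^{1/2}$. Beck \cite{beck} found sets with
$$\sup_{\Omega~\mathrm{convex}}|D(P,\Omega)|\lesssim N^{1/3}(\log N)^4.$$

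The order $N^{1/3}$ is known to be attained when the curvature lies between two positive constants. In that case the square grid works, by a theorem of van der Corput \cite{vdc}, and Jarn\'ik \cite{jar} showed that it does no better. The lower bound on the curvature is essential for this. Every lattice has discrepancy $\gtrsim N^{1/2}$ for convex sets (Pillichshammer \& Sonnleitner \cite{ps}). The obstruction is a straight piece of boundary along a row of points, and smooth domains can have such pieces too.

\subsection{Results.}
For $p>1$ and $A\geq10$, let $\mathcal D(p,A)$ be the family of compact sets $\Omega\subset\mathbb R^2$ bounded by a simple closed curve of length at most $A$ with the following properties: the curve consists of at most $A$ arcs with absolutely continuous unit tangent, and its curvature satisfies $\|\kappa\|_{L^p(\partial\Omega)}\leq A$. The curvature may vanish, be unbounded, and change sign infinitely often.

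\begin{theorem}
For every $p>1$ and $A\geq 10$ there are $c,C>0$ such that, for all $N\geq1$,
$$ cN^{1/3}\leq\inf_{\#P=N}\ \sup_{\Omega\in\mathcal D(p,A)}|D(P,\Omega)|\leq CN^{1/3}.$$
\end{theorem}

The lower bound is Schmidt's argument, and the upper bound is the new part. We know of no earlier bound of this order even for convex sets with curvature bounded from above, where the best published estimate we are aware of is Beck's.

Unlike convexity, the hypothesis is stable under smooth changes of coordinates. On a compact smooth Riemannian surface $\Sigma$ without boundary, such as the sphere, define $\mathcal D_\Sigma(p,A)$ in the same way using geodesic curvature.

\begin{theorem}
For every $p>1$, $A\geq10$ and $N\geq 1$ there is a set $P\subset\Sigma$ of $N$ points with
$$\sup_{\Omega\in\mathcal D_\Sigma(p,A)}\left|\#(P\cap\Omega)-N\frac{|\Omega|}{|\Sigma|}\right|\lesssim N^{1/3},$$
where the implicit constant depends only on $\Sigma$, $p$ and $A$.
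\end{theorem}

\subsection{The idea.}
This paragraph is informal and is not used in the proofs. We cut the square into cells of side about $N^{-1/3}$ and fill each with a rotated and shifted square lattice. A curve causes a large error in a cell only if it is nearly parallel to a short lattice vector there. We call this a resonance. If neighboring cells have the same angle, a curve can stay in resonance for a long time. If their angles are independent, resonances are isolated, the curve can choose the sign of each error, and every dyadic size of error contributes $N^{1/3}$. We interpolate between these two cases. Resonances then come in short runs, inside which the independent shifts cause cancellation. The runs are themselves clustered, so that a curve meets few of them. A curve could undo these gains by turning sharply inside a cluster, and the $L^p$ bound prevents it from doing so often.

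Several ingredients are classical. Random shifts of lattices go back to Kendall \cite{ken}. Lemma 1 is a local form of the usual Fourier estimate for lattice points in polygons (see Brandolini, Colzani \& Travaglini \cite{bct}). Rational directions are avoided by nested intervals as in Schmidt \cite{game}. The decomposition of a curve into scales is a chaining argument in the sense of Dudley \cite{dud}.

\subsection{Outlook.}
The curvature of a general convex curve is a finite measure, which corresponds to $p=1$. We do not settle that case: our constants degenerate as $p\to1$, and we do not know whether some unbounded factor is needed in Beck's theorem. The assumption $p>1$ enters in two places, in the first step of Lemma 4 and in the first case of Lemma 5. Our construction is random, and an explicit one would be of interest.

\section{Proofs}

By H\"older's inequality we may assume $1<p\leq2$. We fix
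$$\varepsilon=\frac{p-1}{10},\qquad \beta=\left\lceil\frac{100}{\varepsilon}\right\rceil,\qquad \delta=\frac1{2\beta-1}-\frac1{2\beta},\qquad \omega_j=2^{\beta j}.$$
Implicit constants depend only on $p$ and $A$, and $N$ is large. The phrase `with high probability' means with probability $1-o(1)$ as $N\to\infty$. We repeatedly use Hoeffding's inequality \cite{hoe}: independent variables $Z_q$ with mean zero satisfy
$$\mathbb P\Big(\big|\sum Z_q\big|>x\big(\sum\|Z_q\|_\infty^2\big)^{1/2}\Big)\leq2e^{-x^2/2}.$$

\subsection{The construction.}
Choose powers of two $L$ and $m$ with $2L^3\leq N<16L^3$ and $m\asymp L^{1/10}$. We work in the square $[0,L)^2$ and aim for errors $O(L)$. Write $N=(L/m)^2N_1+N_0$ with integers $N_1$ and $0\leq N_0<(L/m)^2$, and define the real number $M$ by $N_1=(M+1)m^2$. Then $L\leq M\leq16L$. A \emph{square of level} $j$ is a dyadic square of side $2^j$. Squares of level $0$ are \emph{cells}, and dyadic squares of side $m$ are \emph{blocks}.

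For $t\geq1$, let $\mathcal R_t\subset\mathbb R$ be the set of all arguments of nonzero vectors of $\mathbb Z^2$ of length at most $\sqrt M/t$. It is invariant under $\theta\mapsto-\theta$ and $\theta\mapsto\theta+\pi/2$. Independent integer vectors have determinant at least $1$ in absolute value, so $\mathcal R_t$ is $t^2/M$-separated.

\smallskip
\emph{The angles.} Let $j_*$ be minimal with $\omega_{j_*}\geq4M$. We assign real numbers $\Theta_S$ to squares from the top down, starting with $\Theta_S=0$ on level $j_*+1$. Suppose that $S$ has level $j$ and is child number $q\in\{0,1,2,3\}$ of $S'$. We put $\Theta_S=\Theta_{S'}+\xi_S$, where $\xi_S$ is uniformly distributed on
$$\left\{\xi\in\frac{\omega_j}{M}[2q,2q+1]:\ \dist\big(\Theta_{S'}+\xi,\mathcal R_{\sqrt{2\omega_j}}\big)\geq\frac{9\omega_{j-1}}M\right\}.$$
Given the higher levels, these choices are independent. By separation, the distance condition removes at most a fraction $18\cdot2^{-\beta}$ of the interval. If $S\neq\tilde S$ have level $j$ and lie in a common square of level $j_*$, and $S''$ is a subsquare of $S$, then
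\begin{equation}\label{sep}
0\leq\Theta_{S''}-\Theta_S\leq\frac{8\omega_{j-1}}M,\qquad|\Theta_S-\Theta_{\tilde S}|\geq\frac{\omega_j}{2M}.
\end{equation}
The first bound is a geometric sum. The second follows from the first by looking at the highest level on which the ancestors of $S$ and $\tilde S$ differ.

\smallskip
\emph{The lattices.} For a cell $Q$, let $\Lambda_Q$ be $M^{-1/2}\mathbb Z^2$ rotated by $\Theta_Q$. For $v\in\Lambda_Q\setminus\{0\}$ and a direction $\theta$, define
$$t_v=\frac1{|v|}\leq\sqrt M,\qquad a_v(\theta)=M\angle(v,\theta),\qquad\rho_v(\theta)=\frac{t_v^2}{\max(t_v,a_v(\theta))},$$
where $\angle\in[0,\pi/2]$ is the angle between the two lines. We claim that
\begin{equation}\label{axes}
\rho_v(0)+\rho_v(\pi/2)\lesssim1.
\end{equation}
This is clear if $t_v^2<2$. Otherwise choose $j$ with $2\omega_j\leq t_v^2<2\omega_{j+1}$. The distance condition and \eqref{sep} give $a_v\geq\omega_{j-1}\gtrsim t_v^2$ for both axes.

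Given the angles, we choose independent shifts $z_Q$, uniform modulo $\Lambda_Q$, and put $Q\cap(\Lambda_Q+z_Q)$ into $P$. For a set $U$, let
$$X_Q(U)=\#\big(U\cap Q\cap(\Lambda_Q+z_Q)\big)-M|U\cap Q|,\qquad E_Q=X_Q(Q),$$
$$Y_Q(U)=X_Q(U)-E_Q|U\cap Q|,\qquad Y(U)=\sum_QY_Q(U).$$
All these have mean zero over the shifts, and $Y_Q(Q)=0$.

\smallskip
\emph{The remaining points.} Lemma 1 below gives $|E_Q|\lesssim\log^2L$. So, with high probability, $E_B=\sum_{Q\subset B}E_Q$ satisfies $|E_B|\leq m^2/2$ for every block $B$. We divide $B$ into $m^2-E_B$ rectangles of equal area and diameter $O(1)$ and add one new point in each. Every block now holds exactly $N_1$ points. Finally we add $N_0$ points, one in each of $N_0$ rectangles of equal area and diameter $O(L/\sqrt{N_0})$ that tile $[0,L)^2$.

Suppose the boundary of $U\subset[0,L)^2$ consists of $O(1)$ curves of length $O(L)$. Then it meets $O(L)$ of all these rectangles, and therefore
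\begin{equation}\label{split}
\#(P\cap U)-\frac N{L^2}|U|=Y(U)+G(U)+O(L),
\end{equation}
where
$$G(U)=\sum_B\sum_{Q\subset B}E_Q\left(|U\cap Q|-\frac{|U\cap B|}{m^2}\right).$$

\subsection{A reduction.}
Let $\mathcal F$ be the class of functions $f:[0,L]\to\mathbb R$ with absolutely continuous derivative and
$$|f|\leq A'L,\qquad|f'|\leq A',\qquad\int_0^L\kappa_f^p\leq A'L,\qquad\mbox{where}\quad\kappa_f=M|f''|.$$
Here $A'$ is a sufficiently large constant. Note that $\int_0^L\kappa_f\lesssim L$. Put
$$U(f,b)=\{(x,y)\in[0,L)^2:x<b,\ y<f(x)\}.$$
We will show that, with high probability,
\begin{equation}\label{goal}
\left|\#(P\cap U(f,b))-\frac N{L^2}|U(f,b)|\right|\lesssim L\qquad\mbox{for all}~f\in\mathcal F,\ 0\leq b\leq L.
\end{equation}
The proof works equally well with the coordinates exchanged, so both versions hold for some $P$.

This implies the upper bound in Theorem 1. Indeed, cut the boundary of $L\Omega$ into $O(1)$ arcs on which the tangent turns by at most $\pi/8$, and keep those that meet the square. Each is a graph over one of the axes, and its linear extension belongs to $\mathcal F$. Subtract from $1_{L\Omega}$ the indicators of the regions under these arcs, with signs that cancel the jumps across the arcs. Off the arcs, the result is bounded, and it is constant on each rectangle of the axis-parallel grid through their endpoints. So, inside the square and outside $O(1)$ graphs, $1_{L\Omega}$ is a signed sum of $O(1)$ indicators of sets as in \eqref{goal}. A graph carries $O(L)$ points, as one sees by applying \eqref{goal} to $f$ and $f+1/M$.

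For a power of two $s\in[1,L]$, let $f_s$ be the piecewise linear function that equals $\lfloor Mf\rfloor/M$ at the multiples of $s$. On a dyadic interval $I$ of length $s$ we have
\begin{equation}\label{interp}
M|f-f_s|\leq1+s\int_I\kappa_f,\qquad M|f'-f_s'|\leq1+\int_I\kappa_f.
\end{equation}
The slopes of $f_s$ are bounded, and $Mf_s'$ has total variation $O(L)$.

It suffices to prove \eqref{goal} for the sets $U(f_1,b)$ with $b\in L^{-1}\mathbb Z$. To see this, extend $\kappa_f$ by zero, fix a smooth compactly supported $\phi\geq0$ equal to $1$ on $[-1,1]$, and put $f^\pm=f\pm(1+\kappa_f*\phi)/M$. These functions lie in $\mathcal F$ for a larger value of $A'$. They satisfy $f_1^-\leq f\leq f_1^+$ and $M\int(f_1^+-f_1^-)\lesssim L$. Hence $U(f,b)$ is squeezed between two sets of the special form whose areas differ by $O(1)$.

Only finitely many polygons occur from now on, and almost surely no lattice point lies on the boundary of any of them.

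\subsection{A Lemma on polygons.}
The logarithm in the next estimate depends on the thickness of the polygon and not on $N$.

\begin{lemma}
Let $h\geq2$. Let $\Pi$ be the intersection of an axis-parallel rectangle in a cell $Q$ with one, two or three half-planes. Suppose that their boundary lines meet $Q$ and have bounded slopes that differ by $O(h/M)$, and that $\Pi$ lies within distance $O(h/M)$ of one of these lines. Then, for every shift,
$$|X_Q(\Pi)|+|Y_Q(\Pi)|\lesssim(\log h)^2\big(1+\max\rho_v(\theta)\big).$$
The maximum is over the directions $\theta$ of the lines and all $v\in\Lambda_Q\setminus\{0\}$ with $a_v(\theta)\leq C_0ht_v$, for a constant $C_0$. For axis-parallel rectangles both errors are $O(\log^2L)$.
\end{lemma}

\begin{proof}
We may assume $h\leq M$, since the hypotheses involving $h$ always hold for $h=M$. Let $\mu_0$ be the slope of the distinguished line and let
$$T(x,y)=\Big(x,\frac Mh(y-\mu_0x)\Big).$$
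The lattice $T\Lambda_Q$ has density $h$. Its dual vectors are
$$\xi=\Big(k_1+\mu_0k_2,\ \frac hMk_2\Big),\qquad k=Mv^\perp,\quad v\in\Lambda_Q,$$
and $\xi\cdot Tw=k\cdot w$ for all $w$. We have $|k|\lesssim|\xi_1|+(M/h)|\xi_2|$. If $w$ is a unit vector of direction $\theta$, then
\begin{equation}\label{dual}
|k\cdot w|\asymp\frac{a_v(\theta)}{t_v},\qquad\rho_v(\theta)\asymp\frac M{|k|\max(1,|k\cdot w|)}.
\end{equation}

Write $T\Pi$ as an intersection of $O(1)$ half-planes, four of which cut out an axis-parallel rectangle of bounded size. Moving them all inward or outward by $1/h$ gives polygons $\Pi^\pm$ whose areas differ by $O(1/h)$. The convolutions of $1_{\Pi^\pm}$ with a smooth bump of radius $1/h$ enclose $1_{T\Pi}$. By the divergence theorem,
$$|\widehat{1_{\Pi^\pm}}(\xi)|\lesssim\sum_u\frac1{(1+|\xi|)(1+|\xi\cdot u|)},$$
where $u$ runs over the normalizations of $Te_1$, $Te_2$ and $T(1,\mu)$ for the given slopes $\mu$. Poisson summation yields
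$$|X_Q(\Pi)|\lesssim1+\sum_u\ \sum_{1\leq R_2\leq R_1}\frac1{1+R_1/h}\cdot\frac h{R_1R_2}\#\{\xi\neq0:|\xi|\leq R_1,\ |\xi\cdot u|\leq R_2\},$$
with $R_1,R_2$ powers of two. If the vectors counted span the plane, there are $O(R_1R_2/h)$ of them. Otherwise they are multiples of a shortest one $\xi$, and there are at most $2R_1/|\xi|$. Consequently
$$|X_Q(\Pi)|\lesssim(\log h)^2\Big(1+\max_u\max_{0<|\xi|<h}q(\xi,u)\Big),\qquad q(\xi,u)=\frac h{|\xi|\max(1,|\xi\cdot u|)}.$$
For the given slopes we have $|T(1,\mu)|\asymp1$. So $|\xi|<h$ implies $a_v(\theta)\lesssim ht_v$, and \eqref{dual} gives $q\lesssim\rho_v(\theta)$ for the corresponding $u$.

Now let $u=Te_l/d$ with $l\in\{1,2\}$, where $1\leq d=|Te_l|\lesssim M/h$. If $d|\xi_2|\leq4|\xi|$, then $|k|\lesssim(M/h)|\xi|/d$, and \eqref{axes} gives
$$|\xi|\max(1,|\xi\cdot u|)\geq\frac{|\xi|}d\max(1,|k_l|)\gtrsim\frac hM|k|\max(1,|k_l|)\gtrsim h.$$
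Thus $q\lesssim1$. If $d|\xi_2|>4|\xi|$, then $d>4$ and $|u_1|\leq1/d$. It follows that $|\xi\cdot u|\gtrsim|\xi_2|$ and $|k|\lesssim(M/h)|\xi_2|$. Hence
$$|\xi|\max(1,|\xi\cdot u|)\gtrsim|\xi_2|\max(1,|\xi_1|)\gtrsim\frac hM|k|\max(1,|k_1+\mu_0k_2|),$$
and $q\lesssim\rho_v(\arctan\mu_0)$. This proves the bound for $X_Q$.

Taking $\mu_0=0$ and $h=M$ and using \eqref{axes}, we get the bound for rectangles. In particular $|E_Q|\lesssim\log^2M$. The bound for $Y_Q$ follows from $|E_Q||\Pi|\lesssim(h/M)\log^2M\lesssim\log^2h$.
\end{proof}

\subsection{Counting resonances.}
This section concerns the angles only. For a power of two $t\in[1,\sqrt M]$, put
$$r=t^{2\beta/(2\beta-1)},\qquad i=\min\{j:\omega_j\geq r\},\qquad J=\min\{j:\omega_j\geq4t^2\}.$$
Then $i\leq J\leq j_*$. Since $r^2=t^2r^{1/\beta}$, we have
\begin{equation}\label{scales}
2^J\leq4t^{2/\beta},\qquad\frac{r^2}M\leq2^i,\qquad\frac{\omega_i}{2^it^2}\asymp\frac1r.
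\end{equation}
The angles inside a square of level $J$ lie in an interval of length $O(t^2/M)$. So \eqref{sep} and the separation of $\mathcal R_t$ imply the following.
\begin{quote}
$(\ast)$ Fix $\theta$ and $j\leq J$. In a square of level $J$, only $O(1)$ squares of level $j$ contain a cell with $\dist(\theta-\Theta_Q,\mathcal R_t)\lesssim\omega_j/M$.
\end{quote}

Let $g=f_s$ for some $f\in\mathcal F$ and some $s$. Call a cell $Q$ \emph{$(t,j)$-resonant for $g$} if it meets the strip $|y-g(x)|\leq1$ and
$$\dist(\theta-\Theta_Q,\mathcal R_t)\leq\omega_j/M,$$
where $\theta$ is the direction of the graph of $g$ over the column of $Q$. The inequality says that some $v$ has $t_v\geq t$ and $a_v(\theta)\leq\omega_j$. Let $\mathcal N(g;t,j)$ be the number of squares of level $j$ that contain such a cell.

\begin{lemma}
With high probability, for all $g$, all $t$ and all $i\leq j\leq J$,
$$\mathcal N(g;t,j)\lesssim L\,t^{\delta/2}\frac{\omega_j}{2^jt^2}.$$
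\end{lemma}

\begin{proof}
Fix $t$ and $j$. Split $[0,L]$ greedily into $O(L/r)$ intervals $R$ with integer endpoints such that each has length at most $r$ and $Mg'$ oscillates by at most $r$ on it. Record the endpoints. At the start of each interval, also record $Mg'$ rounded to a multiple of $r$ and $Mg$ rounded to a multiple of $r^2$. We call these data a \emph{sketch}.

The recorded slopes, divided by $r$, are integers of size and total variation $O(L/r)$. The first height has $O(L^2/r^2)$ possible values, and each later one has $O(1)$ given the earlier data. So there are at most $\exp(O((L/r)\log2r))$ sketches. A sketch determines $g'$ up to $O(r/M)$ and, by \eqref{scales}, $g$ up to $O(2^i)$.

Fix a sketch. Consider the pairs $(S,R)$ in which $S$ is a square of level $j$ whose columns overlap $R$ and which lies within $O(2^j)$ of the segment recorded over $R$. There are $O(L/2^j)$ of them. Call a pair \emph{bad} if
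$$\dist(\theta_R-\Theta_S,\mathcal R_t)\leq C\omega_j/M,$$
where $\theta_R$ is the recorded direction and $C$ is a large constant. For every $g$ with this sketch, $\mathcal N(g;t,j)$ is at most the number of bad pairs.

Condition on the levels above $J$, and let $K\supset S$ have level $J$. Compare the law of the increments on the chain from $K$ down to $S$ with that of independent uniform variables on the full intervals. Its density is at most
$$(1-18\cdot2^{-\beta})^{-J-1}\lesssim t^{\delta/2}.$$
Under the independent law, $\xi_K$ is uniform on an interval of length $\asymp t^2/M$. Hence a given pair is bad with probability $\lesssim t^{\delta/2}\omega_j/t^2$.

By $(\ast)$, each choice of $(K,R)$ accounts for $O(1)$ bad pairs. The squares $K$ whose columns are not contained in a single $R$ therefore contribute $O(L/r)$ in total. The contributions of the other squares $K$ are independent and lie between $0$ and a constant $C'$. By Chernoff's bound, their sum exceeds twice its mean by $C'x$ with probability at most $e^{-x}$. Take $x$ to be a large multiple of $(L/r)\log2r$ and sum over all sketches. With probability at least $1-e^{-L/r}$ we obtain, for all $g$,
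$$\mathcal N(g;t,j)\lesssim L\,t^{\delta/2}\frac{\omega_j}{2^jt^2}+\frac Lr\log2r.$$
By \eqref{scales} the first term dominates. There are $O(\log^2L)$ pairs $(t,j)$, and $L/r\gtrsim L^{1/3}$.
\end{proof}

We now fix angles for which Lemma 2 holds, and record three consequences. Let $j\leq J$ and $\omega_j\geq t$. Applying the lemma on level $\max(i,j)$ gives
\begin{equation}\label{cells}
\#\{(t,j)\mbox{-resonant cells for}~g\}\lesssim L\,t^{1/10}\frac{\omega_j}{t^2}.
\end{equation}

Next, suppose that $g$ is linear on all dyadic intervals of length $2^J$. For $j<i$, property $(\ast)$ gives $\mathcal N(g;t,j)\lesssim\mathcal N(g;t,i)\lesssim Lt^{\delta/2}/r$. Summing separately over $j<i$ and $j\geq i$, we get
\begin{equation}\label{gain}
\sum_{j\leq J,\ \omega_j\geq t}\frac{t^2}{\omega_j}\,2^{j/2}\,\mathcal N(g;t,j)\lesssim L\,t^{\delta/2}\left(\frac{t^{1+1/(2\beta)}}r+2^{-i/2}\right)\lesssim L\,t^{-\delta/2}.
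\end{equation}
This saving is what removes the logarithms.

Finally, suppose that a cell meets the graph of $g$ and has a vector with $\rho_v(\theta)>1$. Choose $t$ with $t\leq t_v<2t$ and the least $j$ with $\omega_j\geq\max(t,a_v(\theta))$. Since $a_v(\theta)<4t^2$,
\begin{equation}\label{size}
j\leq J,\qquad\mbox{the cell is $(t,j)$-resonant},\qquad\rho_v(\theta)\lesssim t^2/\omega_j.
\end{equation}

\subsection{A maximal inequality.}
From here on, probabilities refer to the shifts. The \emph{tile} of $f$ over a dyadic interval $I$ of length $s\geq1$ consists of $I$ and the values of $\lfloor Mf\rfloor$ at its endpoints and midpoint. It determines $f_s$ on $I$, and also $f_{s/2}$ if $s\geq2$. We call it an \emph{$h$-tile of $f$} if $s\leq h$ and $s\int_I\kappa_f\leq h$.

\begin{lemma}
Fix $s$ and $h\geq4$. To each $h$-tile $\tau$ of length $s$, attach a sum $Z_\tau=\sum_QZ_{\tau,Q}$ over the cells in its columns, where $Z_{\tau,Q}$ depends only on $z_Q$ and has mean zero. Suppose that $\sum_Q\|Z_{\tau,Q}\|_\infty^2\leq\sigma_\tau^2$ with $1\leq\sigma_\tau\lesssim h^{20}$. Then, with probability at least $1-1/L$,
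$$\Big|\sum_{\tau\in F}Z_\tau\Big|\lesssim(\log h)^2\Big(\frac Lh+\sum_{\tau\in F}\sigma_\tau\Big)$$
for every $f\in\mathcal F$ and every set $F$ of $h$-tiles of $f$ of length $s$.
\end{lemma}

\begin{proof}
We first count the sets $F$ of size $n\leq L$. Let $x_1<\dots<x_n$ be the left endpoints. Put $d_1=L$ and
$$d_q=x_q-x_{q-1}+\Big\lceil\int_{x_{q-1}}^{x_q}\kappa_f\Big\rceil\qquad(q\geq2).$$
Since $\sum d_q\lesssim L$, both the number of such sequences and the product $\prod d_q$ are at most $(CL/n)^n$. Given $d_q$ and the preceding triple, the triple $(x_q,\lfloor Mf'(x_q)\rfloor,\lfloor Mf(x_q)\rfloor)$ has $O(d_q^4)$ possible values. The other two values of the tile then have $O(h)$ possibilities each. So there are at most $(hL/n)^{O(n)}$ sets $F$.

The tiles in $F$ use disjoint columns. By Hoeffding's inequality and a union bound, with probability at least $1-1/L$ all sets $F$ satisfy
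$$\Big|\sum_{\tau\in F}Z_\tau\Big|\lesssim\Big(\sum_{\tau\in F}\sigma_\tau^2\Big)^{1/2}\sqrt{n\log(hL/n)},\qquad n=\#F.$$
Apply this to each of the $O(\log h)$ subsets of $F$ on which $\sigma_\tau$ lies between consecutive powers of two $\sigma$ and $2\sigma$. A subset of size $n$ contributes $\lesssim\sigma n\sqrt{\log(hL/n)}$. This is $\lesssim\sigma n\sqrt{\log h}$ if $n\geq Lh^{-21}$. Otherwise it is $\lesssim(L/h)\sqrt{\log h}$, by monotonicity in $n$.
\end{proof}

We apply Lemma 3 only $O(\log^2L)$ times, so with high probability all applications are valid at once.

\subsection{Error bounds for triangles.}
Let $f\in\mathcal F$ and let $I$ be a dyadic interval of length $s\geq2$. The graphs of $f_s$ and $f_{s/2}$ over $I$ bound a triangle $T_I$. In the columns of $I$,
$$1_{\{y<f_{s/2}(x)\}}-1_{\{y<f_s(x)\}}=\eta_I1_{T_I}$$
with a sign $\eta_I$ determined by the tile. Let $\lambda$ be the least power of two with $\lambda\geq\max(1,s^{-1}\int_I\kappa_f)$. We say that $I$ has \emph{type} $(s,\lambda)$, and we write $h=s^2\lambda$. By Jensen's inequality,
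\begin{equation}\label{types}
\#\{I~\mbox{of type}~(s,\lambda)\}\lesssim Ls^{-1}\lambda^{-p}.
\end{equation}
The tile over such an $I$ is an $h$-tile. By \eqref{interp}, $T_I$ lies within vertical distance $2h/M$ of the graph of $f$, and the slopes of its sides differ from $f'$ by at most $h/M$.

Call a cell \emph{cut} if a side of $T_I$ meets its interior. There are $O(s)$ cut cells, and $Y_Q(T_I)=0$ for all other cells. Call a cut cell \emph{crowded} if $Q\cap T_I$ contains more than $C_1h^{1+2\varepsilon}$ lattice points, where $C_1$ is a large constant. Since $M|Q\cap T_I|\lesssim h$, a cell that is not crowded has
\begin{equation}\label{trivial}
|Y_Q(T_I)|\lesssim h^{1+2\varepsilon}.
\end{equation}

\begin{lemma}
With high probability, for all $f\in\mathcal F$ and all types $(s,\lambda)$,
$$\sum_{I~\mathrm{of~type}~(s,\lambda)}\ \sum_{Q~\mathrm{crowded}}|Y_Q(T_I)|\lesssim Lh^{-\delta/4}.$$
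\end{lemma}

\begin{proof}
It suffices to count the lattice points in the crowded pieces. Let such a piece contain $\nu$ points. By Pick's theorem, a convex set $V$ whose lattice points are not collinear contains at most $2M|V|+2$ of them. So the $\nu$ points lie on a line, with a primitive direction vector $v$. They span a length between $(\nu-1)/t_v$ and $\sqrt2$, inside a strip of width $O(h/M)$ around the graph of $f_s$. Let $\theta$ be the direction of this strip, and let $t$ be the power of two with $t\leq t_v<2t$. For large $C_1$ we obtain
$$\nu\lesssim t,\qquad h^{1+2\varepsilon}\leq t\leq\sqrt M,\qquad a_v(\theta)\leq t.$$
In particular $h\leq t^{1-\varepsilon}$, and the cell is $(t,i)$-resonant for $f_s$. Fix $t$. We sort the corresponding cells by the dyadic interval $H$ of length $\ell=2^i\leq4t^{2/\beta}$ that contains their column.

First consider the intervals with $\ell\int_H\kappa_f>t^{1-\varepsilon}$. There are $\lesssim(L/\ell)(\ell^2t^{\varepsilon-1})^p$ of them, and each has $O(\ell)$ cut cells. Since $p(1-\varepsilon)\geq1+8\varepsilon$, they contribute
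$$\lesssim Lt\,\ell^{2p}\,t^{-p(1-\varepsilon)}\lesssim Lt^{-7\varepsilon}.$$

Over any other interval $H$, the tile of $f$ is a $t$-tile. By \eqref{interp}, the points in question lie in the parallelogram
$$V_H=\{(x,y):x\in H,\ |y-f_\ell(x)|\leq4t^{1-\varepsilon}/M\}.$$
Let $\theta_H$ be the direction of $f_\ell$ over $H$. Let $\mathcal Q_H$ be the set of cells that meet $V_H$ and have a primitive vector $v$ with $t\leq t_v<2t$ and $a_v(\theta_H)\leq4t$. This set depends only on the tile and the angles, and it contains our crowded cells. Applying $(\ast)$ with $\omega_j\asymp t$ shows that $\#\mathcal Q_H\lesssim t^{1/\beta}$.

In a cell of $\mathcal Q_H$, the lattice lines parallel to $v$ are $t_v/M$ apart. Only $O(1)$ of them meet $Q\cap V_H$, so $|X_Q(V_H)|\lesssim t$ for every shift. Lemma 3 therefore applies, with $t$ in place of $h$, to
$$Z_H=\sum_{Q\in\mathcal Q_H}X_Q(V_H),\qquad\sigma_H\asymp t^{1+1/(2\beta)}.$$
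The number of points over $H$ is at most $Z_H+O(t^{1/\beta+1-\varepsilon})\leq Z_H+O(t)$. We only need to sum over those $H$ that have a crowded cell with this value of $t$, and there are at most $\mathcal N(f_s;t,i)\lesssim Lt^{\delta/2}/r$ of them. They contribute
$$\lesssim(\log t)^2\Big(\frac Lt+\frac{Lt^{\delta/2}}r\,t^{1+1/(2\beta)}\Big)\lesssim Lt^{-\delta/2}(\log t)^2.$$
Summing over the powers of two $t\geq h$ proves the lemma.
\end{proof}

\begin{lemma}
There is $c>0$ such that, with high probability,
$$\Big|\sum_{I\in F}\eta_IY(T_I)\Big|\lesssim Lh^{-c}$$
for all $f\in\mathcal F$, all types $(s,\lambda)$ and all sets $F$ of intervals of that type.
\end{lemma}

\begin{proof}
\emph{Case 1: $s<8h^{20/\beta}$.} The crowded cells are covered by Lemma 4. By \eqref{types} and \eqref{trivial}, the other cells contribute
$$\lesssim L\lambda^{-p}h^{1+2\varepsilon}=Ls^{2p}h^{-8\varepsilon}\lesssim Lh^{-7\varepsilon}.$$

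\emph{Case 2: $s\geq8h^{20/\beta}$.} We apply Lemma 1 to $Q\cap T_I$, using the sides of $T_I$ that meet the interior of $Q$. It gives $|Y_Q(T_I)|\lesssim e_Q\log^2h$, where $e_Q=1+\max\rho_v(\theta)$. Call the cell \emph{deep} if a vector with $t_v>h^{10}$ takes part in this maximum.

A deep cell is $(t,j)$-resonant for $f_s$ or $f_{s/2}$ with $t\geq h^{10}$ and $\omega_j\asymp t^{11/10}$. By \eqref{cells} there are $\lesssim Lt^{-4/5}$ such cells for each $t$. (If $j>J$, then $t\lesssim1$ and this is trivial.) So there are $\lesssim Lh^{-8}$ deep cells. By \eqref{trivial} and Lemma 4 they contribute $\lesssim Lh^{-\delta/4}$.

Let $Z_I$ be the sum of $\eta_IY_Q(T_I)$ over the cut cells that are not deep. These cells depend only on the tile, on $h$ and on the angles, and they have $e_Q\leq1+h^{10}$. Hence Lemma 3 applies with
$$\sigma_I\asymp(\log h)^2\Big(1+\sum_Qe_Q^2\Big)^{1/2}.$$
By \eqref{size},
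$$e_Q\lesssim s^{1/4}+\sum_{g\in\{f_s,f_{s/2}\}}\ \sum_{t}\ \sum_{j\leq J,\ \omega_j\geq t}\frac{t^2}{\omega_j}\,1_{\{Q~\mathrm{is}~(t,j)\text{-}\mathrm{resonant~for}~g\}},$$
where $t$ runs over the powers of two with $s^{1/4}/2\leq t\leq\min(h^{10},\sqrt M)$. For these $t$ we have $2^J\leq4h^{20/\beta}\leq s/2$, so \eqref{gain} is available for both choices of $g$. Moreover, a square of level $j\leq J$ lies in the columns of a single $I$ and contains $O(2^j)$ cut cells. The triangle inequality in $\ell^2$ now gives
\begin{align*}
\sum_{I\in F}\sigma_I&\lesssim(\log h)^2\Big(\frac Ls\,s^{3/4}+\sum_{g,t,j}\frac{t^2}{\omega_j}\,2^{j/2}\,\mathcal N(g;t,j)\Big)\\
&\lesssim(\log h)^2\Big(Ls^{-1/4}+\sum_{t\geq s^{1/4}/2}Lt^{-\delta/2}\Big)\lesssim Ls^{-\delta/8}(\log h)^2.
\end{align*}
Since $s\geq h^{20/\beta}$, Lemma 3 completes the proof.
\end{proof}

\subsection{Proof of Theorem 1.}
\begin{proof}
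For the upper bound, let $U=U(f_1,b)$ with $f\in\mathcal F$ and $b\in L^{-1}\mathbb Z$. By \eqref{split} and \S2.2, it remains to show that with high probability $|Y(U)|+|G(U)|\lesssim L$ for all such $U$.

Write $[0,\lfloor b\rfloor)$ as a union of $O(\log L)$ dyadic intervals $H$, and telescope from $f_{|H|}$ down to $f_1$ on each of them. This expresses $1_U$ as a sum of three kinds of terms.

\emph{Triangles.} These are the terms $\eta_I1_{T_I}$. By Lemma 5, their total contribution to $Y(U)$ is
$$\lesssim L\sum_{s,\lambda}(s^2\lambda)^{-c}\lesssim L,$$
because $s$ and $\lambda$ run over powers of two.

\emph{Trapezoids.} These are the $O(\log L)$ sets $V=\{x\in H,\ y<f_{|H|}(x)\}$. Only the cells cut by the upper side matter. Lemma 1 with $h=M$, together with \eqref{size} and \eqref{cells}, gives
$$\sum_Q\|Y_Q(V)\|_\infty^2\lesssim(\log L)^4\Big(L+\sum_{t\leq\sqrt M}\ \sum_{j\leq J,\ \omega_j\geq t}L\,t^{1/10}\frac{t^2}{\omega_j}\Big)\lesssim L^{8/5}.$$
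There are $L^{O(1)}$ possible trapezoids. By Hoeffding's inequality, with high probability all of them have $|Y(V)|\lesssim L^{4/5}\sqrt{\log L}$.

\emph{The last column.} The part of $U$ over $[\lfloor b\rfloor,b)$ consists of a rectangle of integer height and a set that meets $O(1)$ cells. The latter contributes $O(M)=O(L)$. The rectangle is one of $L^{O(1)}$ possibilities. By Lemma 1 and Hoeffding's inequality, with high probability each of them contributes $\lesssim\sqrt L\,(\log L)^3$.

Hence $|Y(U)|\lesssim L$. We turn to $G$, which is integration against a density of size $O(\log^2L)$. Replace $f_1$ by $f_s$ with $s\asymp L^{2/5}$. By \eqref{interp} this changes $U$ by a set of area $O(s^2)$, so it changes $G(U)$ by $o(L)$. There are $L^{O(L/s)}$ sets $U(f_s,b)$. For each of them, the coefficients of the $E_Q$ in $G$ are bounded by $1$, and they vanish outside the $O(L/m)$ blocks that meet the boundary. By Hoeffding's inequality, with high probability all these sets satisfy
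$$|G(U(f_s,b))|\lesssim(\log L)^2\sqrt{Lm\cdot(L/s)\log L}\lesssim L^{9/10}.$$
This proves \eqref{goal}, and with it the upper bound.

For completeness we give Schmidt's argument \cite{sch} for the lower bound, with smooth bumps in place of circular caps. Let $K=\lfloor cN^{1/3}\rfloor$ with $c$ small, and fix a nonzero smooth $\psi\geq0$ supported in $(0,2\pi)$. For $S\subset\{0,\dots,K-1\}$, let $\Omega_S$ be the set with radial function
$$\frac14+\eta\sum_{q\in S}\psi(K\theta-2\pi q),\qquad0\leq\theta<2\pi,$$
about the center of the unit square. Choose $\eta\asymp K/N$ so that each bump has area $1/(2N)$. The perturbation has $C^2$ norm $O(c^3)$, so every $\Omega_S$ is convex and belongs to $\mathcal D(p,A)$. Each bump has discrepancy at least $1/2$ in absolute value, and at least half of the bumps have the same sign. If $S$ is the set of those, then $|D(P,\Omega_S)-D(P,\Omega_\emptyset)|\geq K/4$. For bounded $N$, a disk of area $1/(2N)$ suffices.
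\end{proof}

\subsection{Proof of Theorem 2.}
\begin{proof}
Take a smooth triangulation of $\Sigma$ and cut each triangle into three quadrilaterals. Each quadrilateral $\Sigma_q$ is the image of $[0,1]^2$ under a diffeomorphism $\Phi_q$ defined near the square. We may assume that $\Phi_q$ has constant Jacobian on the square: reparametrize first $x$ by its marginal distribution function and then $y$ by its conditional distribution function. Choose integers $N_q=N|\Sigma_q|/|\Sigma|+O(1)$ with sum $N$, and place in $\Sigma_q$ the image of the $N_q$-point set constructed above.

Given $\Omega\in\mathcal D_\Sigma(p,A)$, cut its boundary into $O(1)$ arcs, so short that those meeting $\Sigma_q$ stay in a fixed compact part of the chart. A smooth change of coordinates turns a curvature $\kappa$ into one of size $O(1+|\kappa|)$. The reduction of \S2.2 therefore applies to $\Phi_q^{-1}(\Omega)$, provided $A'$ is large enough in terms of $\Sigma$, $p$ and $A$. By \eqref{goal}, the error in $\Sigma_q$ is $O(N^{1/3})$. Summing over $q$ gives the result.
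\end{proof}

\end{document}
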